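\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ack}{Ack}
\DeclareMathOperator{\enc}{enc}
\DeclareMathOperator{\dist}{dist}

\title{Hypergraph removal requires Ackermann-type bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gishboliner and Shapira proved that the removal lemma for a $k$-uniform hypergraph $F$ has polynomial bounds only when $F$ is $k$-partite. Their lower bound for the remaining $F$ is quasi-polynomial, while the known upper bounds lie at level $k$ of the Ackermann hierarchy. We show that for every $k\ge 3$, the complete $k$-uniform hypergraph on $2k+1$ vertices requires a bound at level $k-1$. In particular, the hypergraph removal lemma has no primitive recursive bound. For graphs, we show that the $K_5$-removal lemma has no single-exponential bound. Among complete $k$-uniform hypergraphs on more than $k$ vertices, only the triangle may still have a quasi-polynomial removal lemma. The constructions combine Behrend's sum-of-squares argument with secret sharing.
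\end{abstract}

\section{Introduction}

For a $k$-uniform hypergraph ($k$-graph) $F$ and $\eps>0$, let $\delta(F,\eps)$ be the supremum of all $\delta$ with the following property: for large $n$, every $n$-vertex $k$-graph with $\eps n^k$ edge-disjoint copies of $F$ contains at least $\delta n^{v(F)}$ copies of $F$. The hypergraph removal lemma says that $\delta(F,\eps)>0$. It goes back to Ruzsa and Szemer\'edi \cite{RSz} in the case of the triangle, and was proved in general by Gowers \cite{Gowers07} and by Nagle, R\"odl, Schacht and Skokan \cite{NRS,RS}; see also Tao \cite{Tao}.

These proofs give enormous bounds. Put $\Ack_1(x)=2^x$, and let $\Ack_{j+1}(x)$ be the result of applying $\Ack_j$ to the number $1$ a total of $x$ times. Thus $\Ack_2$ is the tower function. The known upper bounds on $1/\delta(F,\eps)$ for $k$-graphs are of $\Ack_k$-type. For graphs, the best one is Fox's $\Ack_2(O(\log(1/\eps)))$ \cite{Fox}. Gowers \cite{Gowers97} and Moshkovitz and Shapira \cite{MS} showed that $\Ack_k$-type growth is unavoidable in the regularity lemmas behind the removal lemma. This does not imply any lower bound for the removal lemma itself.

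The known lower bounds are far smaller. Using Behrend's construction \cite{Behrend}, Ruzsa and Szemer\'edi showed that $1/\delta(K_3,\eps)\ge \exp(c\log^2(1/\eps))$, and Alon \cite{Alon} extended this to all non-bipartite graphs. Confirming a conjecture of Kohayakawa, Nagle and R\"odl \cite{KNR}, Gishboliner and Shapira \cite{GS} extended it to every $k$-graph that is not $k$-partite. They thereby characterized the $F$ with a polynomial removal lemma. For the simplex $K_{k+1}^{(k)}$, Rankin's construction \cite{Rankin} gives a power of the logarithm that grows with $k$. All of these bounds are \emph{quasi-polynomial}, that is, of the form $\exp(\log^{O(1)}(1/\eps))$. To our knowledge, no graph or hypergraph was known to require more; see the surveys \cite{CF,GSsurvey}.

We show that Ackermann-type growth is necessary. For $2\le r\le k$, the \emph{$r$-shadow} $\partial_rF$ is the $r$-graph formed by the $r$-subsets of the edges of $F$. One of the two main lemmas of \cite{GS} rules out a polynomial bound when $\partial_2F$ has a clique on $k+1$ vertices. Our main result says that cliques in higher shadows force correspondingly higher levels of the Ackermann hierarchy.

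\begin{theorem}\label{thm:main}
Let $F$ be a $k$-graph and let $j\ge1$. Suppose that $\partial_{j+1}F$ has a clique on $2k+1$ vertices, or that $\partial_{j+2}F$ has a clique on $k+1$ vertices. Then there is $c>0$ such that for all small enough $\eps$,
\[
\frac{1}{\delta(F,\eps)}\ \ge\
\begin{cases}
\exp\exp\big(c\sqrt{\log(1/\eps)}\big) & \text{if } j=1,\\[2pt]
\Ack_j\big(\lfloor c\log(1/\eps)\rfloor\big) & \text{if } j\ge2.
\end{cases}
\]
\end{theorem}

For example, $K_7^{(3)}$ requires a tower-type bound. More generally, $K_{2k+1}^{(k)}$ requires $\Ack_{k-1}$ for $k\ge3$, and the simplex $K_{k+1}^{(k)}$ requires $\Ack_{k-2}$ for $k\ge4$. Hence no primitive recursive function of $k$ and $1/\eps$ bounds $1/\delta(K_{k+1}^{(k)},\eps)$. For graphs we prove more.

\begin{theorem}\label{thm:graphs}
For every graph $F$ there is $c>0$ such that the following holds for all small enough $\eps$.
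\begin{enumerate}
\item If $F$ contains $K_5$, then $1/\delta(F,\eps)\ge \exp\big((1/\eps)^{c\log\log(1/\eps)}\big)$.
\item If $F$ contains $K_4$, then $1/\delta(F,\eps)\ge \exp\exp\big(c\log^{1/3}(1/\eps)\big)$.
\end{enumerate}
\end{theorem}

It follows that for all $t>k\ge2$ with $(t,k)\ne(3,2)$, the $K_t^{(k)}$-removal lemma is not quasi-polynomial. Our results fall short of a full answer in two respects. They leave a gap of one level between $\Ack_{k-1}$ and $\Ack_k$, and in particular they do not decide whether graph removal requires a tower. They also do not improve the known bound for every non-$k$-partite $F$, the triangle being the most notable exception.

We describe our constructions as communication protocols. The link between such protocols and Behrend-type constructions is due to Chandra, Furst and Lipton \cite{CFL}, and was developed for Ruzsa--Szemer\'edi graphs and hypergraphs in \cite{LPS,ASh}. We add private hints to this model.

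Fix $t>k\ge2$. There are $t$ \emph{players}, and player $i$ holds an input $x_i$ from a finite set $X_i$. Write $x_e=(x_i)_{i\in e}$ for $e\subseteq[t]$. A \emph{statement} is a set $S\subseteq X=X_1\times\dots\times X_t$. An \emph{$r$-local $k$-private protocol} for $S$ consists of the following.
\begin{itemize}
\item \emph{Hints.} For each $x\in S$ there is a random element $y$ of a fixed finite set $Y=Y_1\times\dots\times Y_t$. We require \emph{privacy}: for every $x\in S$ and every $e$ with $|e|\le k$, the tuple $y_e$ is uniform on $\prod_{i\in e}Y_i$.
\item \emph{Messages.} Each set $e$ with $|e|\le r$ announces a binary string $M_e(x_e,y_e)$ of fixed length, possibly zero. The list of messages is the \emph{transcript}.
\item \emph{A referee.} This is a Boolean circuit that reads the transcript and accepts or rejects. We require \emph{soundness}: for every $(x,y)\in X\times Y$, if the referee accepts then $x\in S$.
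\end{itemize}
The protocol is \emph{complete} if the referee always accepts when $x\in S$ and $y$ is drawn as prescribed. Its \emph{length} is the length of the transcript. Its \emph{size} is the length plus the number of gates of the referee. For a finite abelian group $A$, let $Z(A)=\{x\in A^t: x_1+\dots+x_t=0\}$. Our first lemma turns short protocols for this statement into lower bounds.

\begin{lemma}\label{lem:transfer}
Let $2\le r\le k<t$, and let $F$ be a $k$-graph such that $\partial_rF$ has a clique on $t$ vertices. There are $c_F,C_F>0$ with the following property. Suppose that $Z(A)$ has an $r$-local $k$-private protocol of length at most $\ell$, which accepts with probability at least $2^{-\ell}$ when $x$ is uniform in $Z(A)$. Then $\delta(F,c_F4^{-\ell})\le C_F/|A|$.
\end{lemma}

The other two lemmas supply the protocols. Logarithms are to base $2$, and $\lambda_j(N)$ denotes the least integer $x\ge0$ with $\Ack_j(x)\ge N$. Implicit constants may depend on $F$, $t$ and $j$.

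\begin{lemma}\label{lem:protocols}
Suppose that $r_0=2$ and $t\ge2k+1$, or that $r_0=3$ and $t\ge k+1$. For every $j\ge1$, the statement $Z(\Z_2^N)$ has a complete $(r_0+j-1)$-local $k$-private protocol of length $O(\log^2N)$ if $j=1$, and of length $O(\lambda_j(N))$ if $j\ge2$.
\end{lemma}

\begin{lemma}\label{lem:graphs}
Let $r=k=2$ and let $N$ be large. If $t=5$, then $Z(\Z_2^N)$ has a protocol as in Lemma \ref{lem:transfer} with $\ell=O(\log N/\log\log N)$. If $t=4$, then there is a group $A$ with $|A|\ge2^N$ such that $Z(A)$ has a complete protocol of length $O(\log^3N)$.
\end{lemma}

Here is the idea. Behrend's argument checks many additions at once through a single sum of squares, which involves only inner products between pairs of players. To use it one must know the carry in each addition. Announcing the carries is what limits this argument to quasi-polynomial bounds. We instead split the carries into random shares. The assertion that these shares are well formed is a shorter system of equations, so we can recurse. To climb the Ackermann hierarchy, we hide an entire transcript in the same way. This raises the locality by one and iterates the previous bound.

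The sharing schemes are those of Shamir \cite{Shamir} and of Ben-Or, Goldwasser and Wigderson \cite{BGW}. Verifying a computation through its shares is familiar from zero-knowledge proofs \cite{IKOS}. The case of $K_5$ also uses the concentration idea of Fox and Loh \cite{FL} and of Alon, Moitra and Sudakov \cite{AMS}.

Lemmas \ref{lem:transfer} and \ref{lem:protocols} are proved in Section \ref{sec:hyper}, and Lemma \ref{lem:graphs} in Section \ref{sec:graphs}. We first deduce the theorems.

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:graphs}]
The function $\delta(F,\eps)$ is nondecreasing in $\eps$. So if $\eps$ is small and we have a protocol as in Lemma \ref{lem:transfer} with $|A|\ge2^N$ and $\ell\le\frac13\log(1/\eps)$, then $1/\delta(F,\eps)\ge2^N/C_F$.

For Theorem \ref{thm:main}, apply Lemma \ref{lem:protocols} with $(r_0,t)=(2,2k+1)$ or $(3,k+1)$, according to which hypothesis holds. For a small enough $c>0$ we may take $N=\lfloor\exp(c\sqrt{\log(1/\eps)})\rfloor$ if $j=1$, and $N=\Ack_j(\lfloor c\log(1/\eps)\rfloor)$ if $j\ge2$. For Theorem \ref{thm:graphs}, Lemma \ref{lem:graphs} allows $N=\lfloor(1/\eps)^{c\log\log(1/\eps)}\rfloor$ and $N=\lfloor\exp(c\log^{1/3}(1/\eps))\rfloor$, respectively. Decreasing $c$ gives the stated bounds.
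\end{proof}

\section{Proofs of Lemmas \ref{lem:transfer} and \ref{lem:protocols}}\label{sec:hyper}

We begin with the construction of the hypergraph. As in \cite{Alon,GS}, we control the copies of $F$ by passing to its core.

\begin{proof}[Proof of Lemma \ref{lem:transfer}]
Let $F_0$ be a subgraph of $F$ with the fewest vertices for which there is a homomorphism $\rho:F\to F_0$. By minimality, every homomorphism from $F_0$ to itself is a bijection, and hence an automorphism. Any two vertices of the given clique lie in an edge, so $\rho$ is injective on this clique. Thus $\partial_rF_0$ also has a clique on $t$ vertices, and we identify its vertex set with $[t]$.

Put $\Omega_i=X_i\times Y_i$ for $i\in[t]$, and let $\Omega_u$ be a single point for every other $u\in V(F_0)$. Drawing $x$ uniformly from $Z(A)$ and then drawing the hints gives a random $\omega\in\prod_u\Omega_u$. Since $t>k$ and the hints are private, any $k$ coordinates of $\omega$ are independent and uniform. Fix an accepted transcript $\tau$ that occurs with probability at least $4^{-\ell}$.

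Take disjoint sets $W_v$, $v\in V(F)$, of a common large size $m$ divisible by every $|\Omega_u|$. Label the vertices of $W_v$ by the elements of $\Omega_{\rho(v)}$, using each label equally often. We define a $k$-graph $H$ on these $n=v(F)m$ vertices. For $h\in E(F)$, a tuple in $\prod_{v\in h}W_v$ carries one label from each $\Omega_u$ with $u\in\rho(h)$. Make it an edge if every message $M_e$ with $e\subseteq\rho(h)\cap[t]$, computed from these labels, agrees with $\tau$.

To find many edge-disjoint copies of $F$, draw $\omega$, and then independently choose for each $v$ a uniform vertex $w_v\in W_v$ with label $\omega_{\rho(v)}$. With probability at least $4^{-\ell}$, the map $v\mapsto w_v$ embeds $F$ in $H$. For each $h\in E(F)$ the tuple $(w_v)_{v\in h}$ is uniform, so a given edge of $H$ is used with probability at most $m^{-k}$. Hence every set of edges that meets all copies of $F$ has size at least $4^{-\ell}m^k$. A maximal family of edge-disjoint copies therefore has at least $4^{-\ell}m^k/e(F)=c_F4^{-\ell}n^k$ members.

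Next we count all copies. Sending $W_v$ to $\rho(v)$ defines a homomorphism $H\to F_0$. Every copy of $F$ contains a copy of $F_0$, which this homomorphism maps isomorphically onto $F_0$. So it contains $t$ vertices with labels $(x_i,y_i)\in\Omega_i$, $i\in[t]$, any $r$ of which lie in an edge of $H$. The transcript of $(x,y)$ is then $\tau$, and soundness gives $x\in Z(A)$. At most $n^t/|A|$ tuples of vertices have such labels. Hence $H$ has at most $C_Fn^{v(F)}/|A|$ copies of $F$.
\end{proof}

We turn to Lemma \ref{lem:protocols}. We refer to $r_0=2$, $t\ge2k+1$ as \emph{Case A}, and to $r_0=3$, $t\ge k+1$ as \emph{Case B}. The protocols are built in stages. The \emph{data} $d_i$ of player $i$ consists of its input and all the hints it has received so far.

A \emph{linear equation} modulo $m\ge2$ is a congruence
\[
f_1(d_1)+\dots+f_t(d_t)\equiv0\pmod m,
\]
where the \emph{terms} $f_i$ are arbitrary functions with values in $\{0,\dots,m-1\}$. In Case A all equations are linear. In Case B we also allow equations with one further term $f_0(d_a,d_b)$, and we say that such an equation has \emph{type} $\{a,b\}$. The linear equations form a type of their own. There are $O(1)$ types, and an equation has at most $s=t+1$ terms. For any two term positions of a given type, some set of at most $r_0$ players can compute both.

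A \emph{system} is a finite list of equations, which we identify with the statement that they all hold. Its \emph{weight} is the larger of $\max m$ and $\sum\lceil\log m\rceil$, where $m$ runs over the moduli of its equations.

A \emph{reduction} from $S$ to a statement $\Sigma\subseteq X\times Y$ has hints, messages and a referee, just as a protocol does. It \emph{succeeds} if the referee accepts and $(x,y)\in\Sigma$. Soundness now means that success implies $x\in S$. Completeness means that the reduction always succeeds when $x\in S$ and $y$ is drawn as prescribed. A protocol is thus a reduction to the empty system.

Reductions can be composed by treating $(x,y)$ as the input of the next one. Lengths add up, and sizes add up to within $O(1)$. Privacy is preserved, because the new hints of any $k$ players are uniform conditionally on all earlier data. If a reduction is invoked on data that violates its statement, we draw its hints uniformly. All reductions in this section are complete.

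We use three operations. The first is to \emph{share} a value $u\in\Z_p$ among a set $U$ of more than $k$ players, by giving them uniformly random elements of $\Z_p$ subject to their sum being $u$. These hints are private.

The second is to \emph{pack} equations. Let $p_1,\dots,p_R$ be distinct primes dividing a number $Q$, and let $w_i\equiv0\pmod{p_i}$, $i\in[R]$, be equations of the same type. By the Chinese remainder theorem, they are together equivalent to the single equation $\sum_i(Q/p_i)w_i\equiv0\pmod Q$, which has the same type.

The third operation certifies that a shared value is a bit.

\begin{claim}\label{claim:bit}
Let $p>10t$ be a prime. There are finite sets $Y_i$, functions $\beta_i:Y_i\to\Z_p$, and $O(1)$ equations modulo $p$ on $\prod_iY_i$ with the following properties.
\begin{enumerate}
\item Every solution $y$ satisfies $\sum_i\beta_i(y_i)\in\{0,1\}$.
\item For each $b\in\{0,1\}$ there is a random solution with $\sum_i\beta_i(y_i)=b$, any $k$ coordinates of which are independent and uniform.
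\end{enumerate}
\end{claim}

\begin{proof}
In Case A, let $y_i=P(i)$, where $P$ is a uniformly random polynomial over $\Z_p$ of degree at most $k$ with $P(0)=b$. Any $k$ of these values are independent and uniform. Choose coefficients $\gamma_i$ such that $\sum_i\gamma_iP'(i)=P'(0)$ for all polynomials $P'$ of degree less than $t$, and set $\beta_i(y_i)=\gamma_iy_i$. Impose the $t-k-1$ linear equations saying that the $y_i$ are the values of a polynomial $P$ of degree at most $k$, and also the equation $\sum_i\gamma_i(y_i^2-y_i)\equiv0$. Since $2k<t$, the last equation says that $P(0)^2=P(0)$.

In Case B, share $b$ among all the players, and let $\beta_i$ be the share of player $i$. For each pair $a<a'$, independently share $\beta_a\beta_{a'}$ among all the players, with shares $z_i^{aa'}$. Impose the equations
\[
\sum_iz_i^{aa'}-\beta_a\beta_{a'}\equiv0\quad(a<a'),\qquad
\sum_i\Big(\beta_i^2-\beta_i+2\sum_{a<a'}z_i^{aa'}\Big)\equiv0.
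\]
They imply that $(\sum_i\beta_i)^2=\sum_i\beta_i$.
\end{proof}

To \emph{commit} to a bit $b$ modulo $p$ is to hand out the hints of Claim \ref{claim:bit}, using fresh randomness, and to add its equations to the system we are reducing to. On every solution of that system, the \emph{committed bit} $\sum_i\beta_i$ really is $0$ or $1$. It is a sum of functions of single players, so it can be inserted into any equation modulo $p$ without changing the type. As a first use, we can change the modulus of an equation.

\begin{claim}\label{claim:modulus}
For every prime $p>10t$, an equation modulo $m$ has a reduction without messages to $O(\log m)$ equations modulo $p$. The implicit constant does not depend on $p$.
\end{claim}

\begin{proof}
The equation says that $\sum_jf_j=m\kappa$ for some integer $0\le\kappa\le s$. Let $f_{j,h}$ and $m_h$, for $0\le h<n=\lfloor\log m\rfloor+1$, be the binary digits of $f_j$ and $m$. Put $E_h=\sum_jf_{j,h}-m_h\kappa\in[-s,s]$. Then $\sum_h2^hE_h=0$ if and only if there are integers $c_0,\dots,c_n$ with $c_0=c_n=0$ and
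\[
E_h+c_h-2c_{h+1}=0\qquad(0\le h<n).
\]
In that case $|c_h|\le s$ for all $h$, by induction. Represent $\kappa$ as a sum of $s$ committed bits, and each $c_h+s$ with $0<h<n$ as a sum of $2s$ committed bits. Impose the displayed equations modulo $p$. Their left sides have absolute value at most $4s<p$, so they hold modulo $p$ exactly when they hold over the integers.
\end{proof}

Let $R$ be a sufficiently large constant, and let $N$ be large in terms of $R$. Fix distinct primes $p_1,\dots,p_R\in[N^3,2N^3]$, and put
\begin{equation}\label{eq:Q}
Q=2^Rp_1\cdots p_R=N^{O(1)}.
\end{equation}
(The factor $2^R$ is needed only in Section \ref{sec:graphs}.) Say that an equation modulo $Q$ \emph{nearly holds} if its left side is within $sQ/N^3$ of a multiple of $Q$. The next claim is our version of Behrend's argument. It needs no announcement of carries.

\begin{claim}\label{claim:behrend}
Consider $n\le N$ equations of one type modulo $Q$. There are $r_0$-local messages of total length $O(\log N)$, and a referee with $\log^{O(1)}N$ gates, such that the following holds. Whenever all the equations nearly hold, the referee accepts if and only if they all hold.
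\end{claim}

\begin{proof}
Let $f_j\in\{0,\dots,Q-1\}^n$ be the vector of the $j$-th terms of the equations, and let $f=\sum_jf_j\in\Z^n$. Expand $f_j=\sum_hN^ha_{j,h}$ in base $N$, using $O(1)$ vectors $a_{j,h}\in\{0,\dots,N-1\}^n$. The messages are the $O(1)$ integers $\langle a_{j,h},f_{j'}\rangle$. Each has $O(\log N)$ bits and can be computed by at most $r_0$ players. From them the referee computes all the numbers $\langle a_{j,h},f\rangle$, and hence $\langle f,f\rangle$. It accepts if
\[
\langle a_{j,h},f\rangle\equiv0\pmod Q\ \text{ for all } j,h,\qquad\text{and}\qquad\langle f,f\rangle\equiv0\pmod{Q^2}.
\]
This clearly happens if all the equations hold.

Conversely, suppose that the referee accepts and that $f=Qz+w$, where $z\in\{0,\dots,s\}^n$ and $\|w\|_\infty\le sQ/N^3$. Each $\langle a_{j,h},w\rangle$ is divisible by $Q$ and has absolute value at most $sQ/N<Q$, so it is zero. Hence $\langle f,w\rangle=0$, and therefore
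\[
\langle f,f\rangle=Q\langle f,z\rangle=Q^2\langle z,z\rangle+Q\langle w,z\rangle.
\]
Thus $Q$ divides $\langle w,z\rangle$. As $|\langle w,z\rangle|\le s^2Q/N^2<Q$, this inner product is zero too. Finally, $\langle w,w\rangle=\langle f,w\rangle-Q\langle z,w\rangle=0$.
\end{proof}

To show that an equation nearly holds, it suffices to check its leading digits. This leads to a shorter system.

\begin{claim}\label{claim:halve}
Let $R\le n\le N$. A system with at most $n$ equations of each type, all modulo $Q$, reduces to a system with at most $n/2$ equations of each type, all modulo $Q$. The reduction is $r_0$-local, and has length $O(\log N)$ and size $\log^{O(1)}N$.
\end{claim}

\begin{proof}
Split the equations of each type into at most $\lceil n/R\rceil$ groups of exactly $R$, adding trivial equations if necessary. In each group, assign the primes $p_1,\dots,p_R$ bijectively to the equations.

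Consider an equation $\sum_jf_j\equiv0\pmod Q$ with assigned prime $p$, and put $u_j=\lfloor pf_j/Q\rfloor$. If $\sum_jf_j=Qz$, then $pz-s<\sum_ju_j\le pz$. So there are bits $b_1,\dots,b_s$ with
\begin{equation}\label{eq:round}
\sum_ju_j+b_1+\dots+b_s\equiv0\pmod p.
\end{equation}
Commit to these bits modulo $p$, and impose \eqref{eq:round}. Conversely, if the left side of \eqref{eq:round} equals $pz$ for some bits $b_i$ and some integer $z$, then $|\sum_jf_j-Qz|\le sQ/p$. So the original equation nearly holds. Adding the messages of Claim \ref{claim:behrend} for each type therefore gives a complete and sound reduction.

We have created at most $C\lceil n/R\rceil$ equations modulo each $p_i$, where $C$ does not depend on $R$. Pack those of each type, $R$ at a time and one for each prime, again adding trivial equations if necessary. This leaves at most $C\lceil n/R\rceil\le2Cn/R$ equations of each type modulo $Q$. For $R\ge4C$ this is at most $n/2$.
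\end{proof}

\begin{claim}\label{claim:base}
Every system of weight at most $L$ has a complete $r_0$-local protocol of length $O(\log^2L)$ and size $\log^{O(1)}L$.
\end{claim}

\begin{proof}
By Claim \ref{claim:modulus}, the system reduces to at most $N=O(L)$ equations modulo any large prime of our choice. Define $Q$ by \eqref{eq:Q} for this $N$, choose the prime $p_1$, and multiply each equation by $Q/p_1$. Apply Claim \ref{claim:halve} $O(\log N)$ times, until fewer than $R$ equations of each type remain. Then announce all of their terms.
\end{proof}

This proves the case $j=1$ of Lemma \ref{lem:protocols}. For the higher levels we verify a transcript without announcing it. We use the following theorem of Spielman \cite{Spielman}. There is $\gamma>0$ such that for every $g$ there is a map $\enc:\{0,1\}^g\to\{0,1\}^m$, with $m=O(g)$, which is computed by a circuit with $O(g)$ gates and whose values at any two distinct points differ in at least $\gamma m$ coordinates.

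\begin{claim}\label{claim:hide}
Suppose that $S$ has a complete reduction to $\Sigma$ of size at most $g$, where $g\ge2$. For each set $e$ that sends a message in it, choose a set $U_e\subseteq[t]$ with $|U_e|>k$. Then $S$ has a complete reduction of size $O(1)$ to the conjunction of $\Sigma$ and a system $\Sigma'$ of weight $O(g\log g)$. Its messages are sent only by the sets $e\cup\{i\}$ with $i\in U_e$.
\end{claim}

\begin{proof}
Pad each message to length $g$. Let $\Gamma$ be a circuit with $O(g)$ NAND gates which takes a transcript $(\sigma_e)_e$ and computes the verdict of the old referee and all the words $\enc(\sigma_e)$. Choose a prime $p>10t$ with $2m\le p=O(m)$.

Hand out the old hints, and evaluate $\Gamma$ on the resulting transcript $(M_e)_e$. Commit modulo $p$ to the values of all inputs and gates of $\Gamma$. For bits $a,b,c$, we have $c=\mathrm{NAND}(a,b)$ exactly when $a+b+2c-2\in\{0,1\}$. So for each gate we commit to one more bit $b'$ and impose $a+b+2c-2\equiv b'$. We also impose that the verdict is acceptance. Finally, for every $e$ and $h\in[m]$, let $c_{e,h}$ be the committed bit for the $h$-th coordinate of $\enc(\sigma_e)$. Share it among $U_e$, with shares $z_{e,h,i}$, and impose $\sum_{i\in U_e}z_{e,h,i}\equiv c_{e,h}$.

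These $O(g)$ equations modulo $p$ form $\Sigma'$. On every solution of $\Sigma'$, the committed bits describe an accepted transcript $(\sigma_e)_e$ together with its encodings. It remains to check with $O(1)$ bits that $\sigma_e=M_e$ for each $e$.

Let $a=\enc(M_e)$, which the set $e$ can compute. On a solution of $\Sigma'$, the Hamming distance between $a$ and $\enc(\sigma_e)$ is
\[
\Delta=\sum_h\big(a_h+(1-2a_h)c_{e,h}\big)\equiv\sum_ha_h+\sum_{i\in U_e}\sum_h(1-2a_h)z_{e,h,i}\pmod p.
\]
Thus $\Delta\equiv\sum_{i\in U_e}G_i$, where $G_i\in\{0,\dots,p-1\}$ is computed by $e\cup\{i\}$. If $\sigma_e=M_e$ then $\Delta=0$. Otherwise $\gamma'\le\Delta/p\le1/2$ for a constant $\gamma'>0$.

Fix an integer $K>2t/\gamma'$, and let $e\cup\{i\}$ announce $\lfloor KG_i/p\rfloor$. The sum of these numbers, divided by $K$, is within $t/K$ of $\Delta/p$ modulo $1$. So it is within $t/K$ of an integer if and only if $\sigma_e=M_e$. The new referee checks this for every $e$.
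\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:protocols}]
The statement $Z(\Z_2^N)$ is a system of weight $N$, so Claim \ref{claim:base} handles $j=1$. For $r\ge r_0$, let $g_r(N)$ be the least integer $g\ge2$ such that every system of weight at most $N$ has a complete $r$-local protocol of size at most $g$. This is finite, since all the terms can be announced, and it is nondecreasing in $N$. Applying Claim \ref{claim:hide} with $\Sigma$ empty and $U_e=[t]$, we get a constant $C$ such that
\begin{equation}\label{eq:rec}
g_{r+1}(N)\le C+g_{r+1}(\phi(N)),\qquad\text{where }\phi(N)=Cg_r(N)^2.
\end{equation}

Let $r=r_0+j-1$, and suppose that $g_r(N)\le\lambda_j(N)^{O(1)}$ for large $N$. This holds for $j=1$ by Claim \ref{claim:base}. The function $\phi$ is nondecreasing, and $\lambda_j(N)\le\lceil\log N\rceil$. Hence, for all large $N$,
\[
\phi(\phi(N))\le(\log\lambda_j(N))^{O(1)}\le\lambda_j(N).
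\]
Using \eqref{eq:rec} twice gives $g_{r+1}(N)\le2C+g_{r+1}(\lambda_j(N))$ for all large $N$. By the definition of $\Ack_{j+1}$, it takes $\lambda_{j+1}(N)$ applications of $\lambda_j$ to bring $N$ down to $1$. Therefore $g_{r+1}(N)=O(\lambda_{j+1}(N))$, and the lemma follows by induction on $j$.
\end{proof}

\section{Proof of Lemma \ref{lem:graphs}}\label{sec:graphs}

In this section $k=2$, and all messages must be sent by pairs. The new tool is that a value can be made known to the three pairs inside a triple while it stays hidden from every other pair.

To express this we use an \emph{extended model}. Besides the $t$ ordinary players, it has an extra player $T$, with no input, for each triple $T\subseteq[t]$. The \emph{view} of a pair consists of its two members and all the triples that contain it. Privacy now means that the hints in each view are jointly uniform, and any subset of a view may send a message. A view contains only two ordinary players, so hints that are given to ordinary players and are $2$-private remain private in this model.

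\begin{claim}\label{claim:simulate}
Consider a reduction from $S$ to $\Sigma$ in the extended model, in which the hints of the triples are elements $\alpha_h\in\Z_{m_h}$, $h\in[n]$. It can be simulated by a $2$-local $2$-private reduction of the same length in the ordinary model, which is complete if the given one is. In the new target statement, each $\alpha_h$ is replaced by a sum of two hints of ordinary players, and two linear equations modulo each $m_h$ are added.
\end{claim}

\begin{proof}
Suppose that $\alpha\in\Z_m$ is given to the triple $\{i,j,l\}$. Draw $u,v\in\Z_m^{\{i,j,l\}}$ uniformly subject to
\[
u_i+u_j+u_l=0,\qquad v_i+v_j+v_l=0,\qquad u_i+v_j=\alpha.
\]
Give $(u_a,v_a)$ to each member $a$ of the triple, and impose the first two equations.

For each single $a$, the hint $(u_a,v_a)$ is uniform whatever $\alpha$ is. The four values held by a pair inside the triple determine $u$, $v$ and $\alpha$. Given $\alpha$, they are uniform among the $m^3$ possibilities consistent with $\alpha$. Since the hints in each view were jointly uniform, the new hints of each pair are jointly uniform.

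Each message is now sent by a pair whose view contains the old sender, using the values of the $\alpha_h$ that this pair reconstructs. If the added equations hold, then all pairs inside a triple reconstruct the same value $u_i+v_j$. So the messages are those of a run of the given reduction, and soundness follows.
\end{proof}

We first treat $t=5$, which falls under Case A. The goal is to shorten a system at a cost of $O(1)$ bits, in place of the $O(\log N)$ bits of Claim \ref{claim:halve}. The following claim will take care of the carries.

\begin{claim}\label{claim:min}
Let $t=5$, let $n$ be large, and let $\theta$ be a fixed real number. Suppose that each player $i$ can compute a vector $g_i\in\Z^n$ with $\|g_i\|_\infty\le n$. Then the statement
\[
\min_{b\in\{0,1\}^n}\langle g_1+\dots+g_5,b\rangle\le\theta
\]
has a complete $2$-local reduction of length $O(1)$ to a linear system of weight $O(n\log\log n)$.
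\end{claim}

\begin{proof}
We start in the extended model. Let $B=\lceil\log^4n\rceil$, and choose a prime $P\in(B,2B]$. Commit modulo $P$ to the coordinates of a minimizing $b$. For each $i\in[5]$, fix triples $T_i,T_i'$ with $T_i\cap T_i'=\{i\}$. Give $T_i$ a fresh uniformly random $c_i\in\Z_P^n$, and give $T_i'$ the vector $c_i'=b-c_i$. No view contains both triples, so these hints are private. Let $\Sigma$ consist of the commitment equations and the conditions $c_i+c_i'\equiv b\pmod P$.

Write $g_i$ as a combination, with fixed coefficients $\pm2^h$, of $O(\log n)$ vectors $a\in\{0,1\}^n$. Split $[n]$ into $\lceil n/B\rceil$ blocks of size at most $B$. For every such vector $a$ and every block $J$, let $\{i,T_i\}$ and $\{i,T_i'\}$ announce the residues modulo $P$ of $\sum_{h\in J}a_hc_{i,h}$ and $\sum_{h\in J}a_hc'_{i,h}$, respectively. When $\Sigma$ holds, the sum of these residues determines the integer $\sum_{h\in J}a_hb_h\in[0,B]$. So the referee can compute $\langle g_1+\dots+g_5,b\rangle$ and compare it with $\theta$. This takes $O((n/B)\log n)$ additions and comparisons of integers with $O(\log n)$ bits. We thus have a complete reduction to $\Sigma$ of size $O(n/\log^2n)$.

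Now apply Claim \ref{claim:hide}, taking $U_e$ to be the three members of $T$ when $e=\{i,T\}$. Its proof applies unchanged, because it gives new hints only to ordinary players, and each new sender $\{i,T,j\}$ with $j\in T$ lies in a view. The length becomes $O(1)$, and we add a linear system of weight $O(n)$.

Finally, apply Claim \ref{claim:simulate}. The conditions $c_i+c_i'\equiv b$ become linear equations. Apart from the system just added, there are $O(n)$ equations, all modulo $P$, and their weight is $O(n\log\log n)$.
\end{proof}

The inner products between pairs are handled as in \cite{FL,AMS}. They are concentrated, so one bit suffices to confirm that such a product is close to its mean.

\begin{claim}\label{claim:round}
Let $t=5$ and let $L$ be large. For every linear system of weight at most $L$ and every distribution on its solutions, there is a $2$-local reduction of length $O(1)$ to a linear system of weight at most $L/\sqrt{\log L}$ that succeeds with probability at least $1/2$.
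\end{claim}

\begin{proof}
Choose $R'=\lfloor\log L/(40\log\log L)\rfloor$ distinct primes in $(50,\log L]$, and let $q\le L^{1/40}$ be their product. By Claim \ref{claim:modulus}, each equation can be turned into $O(\log L)$ equations modulo a prime of our choice, and this produces $O(L)$ equations in all. Assigning the primes greedily, we get $O(L/R')$ equations modulo each of them. After padding and packing, we have a system of $D=\Theta(L/R')$ equations modulo $q$, and $q\le D^{1/20}$. This reduction is complete, so it suffices to treat the packed system, with the induced distribution on its solutions.

Let $f_i\in\{0,\dots,q-1\}^D$ be the vector of terms of player $i$. The system does not change if we replace each $f_i$ by $f_i+\rho_i$ modulo $q$, where the $\rho_i\in\Z_q^D$ are fixed vectors with sum zero. Choose these vectors uniformly at random. For any fixed data, the shifted vectors $f_i$ are then uniform and pairwise independent. For all $i,j\in[5]$, the inner product $\langle f_i,f_j\rangle$ is thus a sum of $D$ independent terms in $[0,q^2]$. Its mean $\mu_{ij}$ does not depend on the data, and its variance is at most $Dq^4\le D^{6/5}$. Put $W=D^{2/3}$. By Chebyshev's inequality, with probability at least $1/2$,
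\begin{equation}\label{eq:conc}
|\langle f_i,f_j\rangle-\mu_{ij}|\le W\qquad\text{for all }i,j\in[5].
\end{equation}
By averaging, we can fix the $\rho_i$ so that \eqref{eq:conc} holds with probability at least $1/2$ under our distribution on solutions. The players announce one bit for each inequality in \eqref{eq:conc}, and the referee requires all of them to hold.

Let $f=\sum_if_i\in\Z^D$ and $\Lambda=\sum_{i,j}\mu_{ij}$, so that \eqref{eq:conc} gives $|\langle f,f\rangle-\Lambda|\le25W$. For $0\le\xi<5q$, the differences $(\xi-jq)^2-(\xi-(j-1)q)^2=(2j-1)q^2-2q\xi$ increase with $j$. Summing the negative ones gives
\[
\sum_{h=1}^D\dist(f(h),q\Z)^2=\langle f,f\rangle+\Psi,\qquad\text{where}\quad
\Psi=\sum_{h=1}^D\sum_{j=1}^5\min\{0,(2j-1)q^2-2qf(h)\}.
\]
The statement $\Psi\le25W-\Lambda$ has the form required by Claim \ref{claim:min} with $n=5D$. Indeed, the $(h,j)$ entry of $g_i$ is $-2qf_i(h)$, with $(2j-1)q^2$ added when $i=1$. We run the reduction of that claim.

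If the system and \eqref{eq:conc} hold, then $\Psi=-\langle f,f\rangle\le25W-\Lambda$, so that reduction succeeds. Conversely, \eqref{eq:conc} and $\Psi\le25W-\Lambda$ together imply $\sum_h\dist(f(h),q\Z)^2\le50W$. So at most $50W$ of the $D$ equations fail.

It remains to exclude these few failures. At most $(Dq)^{50W}$ vectors in $\Z_q^D$ have at most $50W$ nonzero entries. A random vector in $\{0,1\}^D$ is orthogonal modulo $q$ to a given nonzero vector with probability at most $1/2$. So there are $O(W\log D)$ vectors $a\in\{0,1\}^D$ such that no nonzero vector with at most $50W$ nonzero entries is orthogonal to all of them. Adding the linear equations $\langle a,f\rangle\equiv0\pmod q$ for these $a$ makes the reduction sound. The final system has weight
\[
O(D\log\log D+W\log^2D)=O\big(L(\log\log L)^2/\log L\big)\le L/\sqrt{\log L}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:graphs} for $t=5$]
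Start with the uniform distribution on $Z(\Z_2^N)$, and apply Claim \ref{claim:round} repeatedly. Each time, use the distribution of the data conditioned on the success of the earlier rounds. When the weight is bounded, announce all the terms. It takes $O(\log L/\log\log L)$ rounds to pass from weight $L$ to weight $\sqrt L$, so there are $O(\log N/\log\log N)$ rounds in all. Each has length $O(1)$ and succeeds with conditional probability at least $1/2$.
\end{proof}

With four players the commitments of Case A are not available. We replace them by commitments in the extended model.

\begin{proof}[Proof of Lemma \ref{lem:graphs} for $t=4$]
Define $Q$ by \eqref{eq:Q}, with $R\ge1600$. In the extended model we allow five types of equations: the linear equations in the data of the ordinary players, and, for each triple $T$, the equations
\[
\sum_{i\in T}f_i(d_i,d_T)\equiv0,
\]
which we say have type $T$. Any two term positions of a type can be computed within one view. So Claim \ref{claim:behrend} holds in this model, with the same proof.

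Here is how to commit to a bit $b$ modulo $p$. Write $T_l=[4]\setminus\{l\}$. Give a uniformly random $c\in\{0,1\}$ to player $4$, and give $a=b\oplus c\in\{0,1\}$ to $T_4$. Draw $a_1,a_2,a_3\in\Z_p$ uniformly with sum $a$, and give $a_l$ to $T_l$. Of these five hints, a view sees either $a$ and one of the $a_l$, or $c$ and two of the $a_l$. So they are private.

Next, share $a$ among the members of $T_4$. For each $l\le3$, share $a_l$ and $a_lc$ among the members of $T_l$. Impose the seven equations saying that these shares have the correct sums. Each has type $T_l$ for some $l$, since $4\in T_l$ when $l\le3$. Also impose the linear equation saying that the shares of $a_1,a_2,a_3$ add up to the sum of the shares of $a$. On every solution,
\[
a\oplus c=a+c-2ac\equiv(\text{sum of the shares of }a)+c-2\sum_{l\le3}(\text{sum of the shares of }a_lc).
\]
The right side is a sum of functions of single ordinary players, and it lies in $\{0,1\}$. This is the analogue of Claim \ref{claim:bit}.

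The proof of Claim \ref{claim:halve} now goes through with one change. For an equation of type $T$, the congruence \eqref{eq:round} is not of an allowed type. So we share $\sum_ju_j$ among the members of $T$, with shares $z_i$, and replace \eqref{eq:round} by the two equations
\[
\sum_ju_j-\sum_{i\in T}z_i\equiv0,\qquad\sum_{i\in T}z_i+b_1+\dots+b_s\equiv0\pmod p.
\]
The first has type $T$ and the second is linear. Iterating as in Claim \ref{claim:base}, we find that any $n$ linear equations modulo $Q$, with $R\le n\le N$, have a complete protocol of length $O(\log^2N)$ in the extended model.

We count the hints that this protocol gives to triples. They come only from commitments. In a halving step with parameter $n'\ge R$, each of the at most $5\lceil n'/R\rceil$ groups makes $s=5$ commitments modulo each $p_i$. Arrange them in batches of $R$, one for each prime. A batch gives $T_4$ an element of $\{0,1\}^R$, which we identify with $\Z_{2^R}$. It gives each other triple an element of $\prod_i\Z_{p_i}\cong\Z_{Q/2^R}$. So the step hands out at most $100\lceil n'/R\rceil\le200n'/R$ elements of cyclic groups whose orders divide $Q$. Over all steps, there are at most $400n/R$ such elements.

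Claim \ref{claim:simulate} now gives a complete reduction of length $O(\log^2N)$ in the ordinary model, from the given $n$ equations to at most $800n/R\le n/2$ linear equations. Their moduli divide $Q$, so after rescaling they are equations modulo $Q$. Starting from $Z(\Z_Q^N)$, we repeat this $O(\log N)$ times and then announce the remaining terms. The resulting protocol has length $O(\log^3N)$, and $|\Z_Q^N|\ge2^N$.
\end{proof}

\end{document}
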